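\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathfrak V}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathrm i}
\newcommand{\I}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Unitary Virasoro modules]{Classification of the unitary Virasoro
modules of finite functional dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The irreducible smooth unitary representations of the Virasoro group of
finite functional dimension are classified. They are the ones whose
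annihilator in the enveloping algebra is not generated by the central
character, and they are exactly the irreducible summands of finite tensor
products of unitary Liu--Lu--Zhao modules $\NN(M,\alpha)$. An explicit list
without repetitions is given. We deduce this from a theorem valid for every
connected manifold: an irreducible smooth unitary representation of the
diffeomorphism group is either faithful over the enveloping algebra of
vector fields, or induced from finite order jets at finitely many points.
Thus Kirillov's construction of representations of finite functional
dimension misses none.
\end{abstract}

\vskip 5pt
\noindent{\em 2020 Math. Subj. Class.:} 17B68, 17B66, 22E66, 22D30, 58D05

\section{Introduction}

As usual $\Z$, $\R$ and $\C$ stand for the integers, the real numbers and
the complex numbers, and $\ii=\sqrt{-1}$. The enveloping algebra
$U(\mathfrak a)$ of a Lie algebra $\mathfrak a$ is always taken over $\C$.

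The {\em Virasoro algebra} $\V$ is spanned by a central element $c$ and
elements $d_m$, $m\in\Z$, with
\[
[d_m,d_n]=(n-m)d_{m+n}+\delta_{m,-n}\frac{m^3-m}{12}\,c .
\]
Its simple weight modules with finite dimensional weight spaces were
classified by Chari and Pressley \cite{CP} in the unitary case and by
Mathieu \cite{Mt} in general. One nonzero finite dimensional weight space
already forces a simple weight module into that list \cite{MZ}.

Simple modules with infinite dimensional weight spaces were found by Zhang
\cite{Zh} and by Conley and Martin \cite{CM}. A much larger supply is due
to Liu, Lu and Zhao \cite{LLZ}. Let $\mathfrak a_r$ be the Lie algebra with
basis $\bar d_0,\dots,\bar d_r$ and bracket
$[\bar d_i,\bar d_j]=(j-i)\bar d_{i+j}$, where $\bar d_j=0$ for $j>r$. For
an $\mathfrak a_r$-module $M$ they let $\V$ act on
$\NN(M,\alpha)=M\otimes\C[t^{\pm1}]$ by $c=0$ and
\begin{equation}\label{llz}
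d_m(v\otimes t^l)=\Big(\alpha+l+\sum_{j=0}^r\frac{m^{j+1}}{(j+1)!}\bar d_j
\Big)v\otimes t^{l+m}.
\end{equation}
These modules are killed by certain quadratic elements
$\omega^{(s)}_{l,m}\in U(\V)$. It is natural to ask which modules are
killed by anything at all, and how far the construction \eqref{llz} is from
giving all of them.

The ideals involved have been studied intensively. Iyudu and Sierra
\cite{IS} showed that proper quotients of $U(\V)/(c-\dot c)$ have finite
Gelfand--Kirillov dimension, and Pham and Tan \cite{PT} showed that there
is no nonzero proper ideal when $\dot c\neq0$. Petukhov and Sierra
\cite{PS} described the Poisson primitive ideals of $S(\V)$, and Pham
\cite{P1,P2} attached primitive ideals of $U(\V)$ to them. A list of ideals
does not give a list of modules, and the simple $\mathfrak a_r$-modules
themselves have been classified only for $r\le2$.

For unitary representations the question is older, and it makes sense on
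any manifold. In 1974 Kirillov \cite{Ki} constructed irreducible unitary
representations of diffeomorphism groups from jets at finitely many points;
see also \cite{VGG}. The orbit method suggests that this construction
yields every irreducible representation of finite functional dimension,
that is, every one realized in functions of finitely many variables. We
know of no earlier proof of this, even for the circle. The corresponding
statement for actions on finite dimensional spaces is a theorem of Chen and
Mann \cite{ChM}.

\

We settle both questions for smooth unitary representations.
Theorem~\ref{main} says that an irreducible one is of Kirillov's type as
soon as a single nonzero element of the enveloping algebra kills it. The
same conclusion holds if its operators $\pi(g)$ satisfy a single linear
relation, or if it has finite functional dimension. For the Virasoro group,
Theorem~\ref{vir} turns this into an explicit list, all of whose members
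are summands of tensor products of modules \eqref{llz}. We do not classify
nonunitary modules, nor the faithful unitary ones, which include the
nontrivial highest weight modules.

The modules $\I(\rho)$ below and their irreducibility go back to
\cite{Ki,VGG}. What is new is that there are no others. The idea of
obtaining a system of imprimitivity from the fixed vectors of local
subgroups is Ismagilov's \cite{Is1,Is2}. Our passage from such a system to
an induced module follows the proof of Mackey's theorem by Poulsen and
{\O}rsted \cite{Or}. Commutators with disjointly supported elements are
familiar from simplicity proofs such as \cite{Ep}.

\

Here is the plan. In Sect.~2 we construct the modules $\I(\rho)$. In
Sect.~3 we attach to every unitary module a spectral measure on the closed
subsets of the manifold. In Sect.~4 we decide when $\I(\rho)$ is
irreducible and when two such modules are isomorphic. In Sect.~5 we prove
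that they exhaust the irreducible modules with nonzero annihilator. Sect.~6
gives the list for the Virasoro algebra, and Sect.~7 contains examples.

\section{Constructing unitary modules from finite sets of points}

Let $X$ be a connected second countable smooth manifold of positive
dimension, without boundary. Let $\g$ be the Lie algebra of compactly
supported vector fields on $X$. For an open set $O$, let $\g(O)$ consist of
the fields with support in $O$. Let $G$ be the universal cover of the
identity component of the Lie group of compactly supported diffeomorphisms
of $X$. The flow of $\xi\in\g$ is written $\exp(t\xi)\in G$.

By a {\em unitary module} we mean a continuous unitary representation
$(\pi,H)$ of $G$ in a separable Hilbert space that is smooth: the space
$H^\infty$ of vectors with smooth orbit map is dense. Irreducibility is
meant topologically. For $v\in H^\infty$ put
$\xi v=\frac d{dt}\pi(\exp(-t\xi))v\big|_{t=0}$. We use the following
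standard facts; see \cite{Ne}.
\begin{enumerate}[(S1)]
\item $H^\infty$ is a $G$-stable $U(\g)$-module, each $\xi\in\g$ is
skew-symmetric on it, and $\pi(g)\xi=(g_*\xi)\pi(g)$.
\item For $v\in H^\infty$ and $u\in U(\g)$, the map $g\mapsto u\pi(g)v$ is
smooth. The vector $\xi_1\cdots\xi_rv$ depends continuously on fields
$\xi_j$ supported in a fixed compact set.
\item Let $D\subset H^\infty$ be a subspace stable under the flow of $\xi$.
A vector of $\overline D$ is orthogonal to $\xi D$ if and only if it is
fixed by this flow.
\end{enumerate}
We write $\Ann H$ for the annihilator of $H^\infty$ in $U(\g)$. Taking
adjoints twice shows that an element which kills a dense subspace of
$H^\infty$ lies in $\Ann H$.

\

For $n\ge1$ let $C_n$ be the manifold of $n$-element subsets of $X$. It is
connected, and $G$ acts on it transitively with smooth local sections. Fix
$F\in C_n$ and a basis of $T_FC_n$. Let $G_F$ be the stabilizer of $F$, and
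put $\Delta(k)=|\det T_Fk|$ for $k\in G_F$.

Let $(\rho,K)$ be a continuous unitary representation of $G_F$. Consider
the maps $s:G\to K$, measurable along local sections, such that
\begin{equation}\label{ind}
s(gk)=\Delta(k)^{1/2}\rho(k)^{-1}s(g),\qquad g\in G,\ k\in G_F.
\end{equation}
For such a map $\|s\|^2$ is a density on $C_n$. Those with
$\int\|s\|^2<\infty$ form a Hilbert space $\I(\rho)$, on which $G$ acts
unitarily by $(\pi(g)s)(g')=s(g^{-1}g')$. We regard its elements as
sections over $C_n$.

The representations $\rho$ that matter come from finite dimensional groups.
For $r\ge0$ consider the manifold of $(r+1)$-jets at $F$ of embeddings of
neighbourhoods of $F$ into $X$. Let $Y$ be the universal cover of the
component of the identity jet. The fields in $\g$ span the tangent spaces
of $Y$, so $G$ acts transitively on $Y$. The stabilizer $N_r$ of the base
point is connected, since $Y$ is simply connected, and it is normal in
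$G_F$. Its Lie algebra $\mathfrak n_r$ consists of the fields with zero
$(r+1)$-jet at $F$. Thus
\[
J_{n,r}=G_F/N_r
\]
is a finite dimensional Lie group, and $Y\to C_n$ is a principal
$J_{n,r}$-bundle. The Lie algebra of $J_{n,r}$ is a sum of $n$ copies of
the algebra of $(r+1)$-jets of vector fields vanishing at a point. Its
group of components is the braid group $\pi_1(C_n)$. We view
representations of $J_{n,r}$ as representations of $G_F$.

\begin{proposition}\label{smooth}
If $(\rho,K)$ is a continuous unitary representation of $J_{n,r}$ in a
separable Hilbert space, then $\I(\rho)$ is a unitary module.
\end{proposition}

\begin{proof}
Let $D$ be the space of smooth maps $Y\to K$ that satisfy \eqref{ind} and
have compact support in $C_n$. In a local trivialization of $Y$ it contains
the product of any test function with any smooth vector of $\rho$, so it is
dense. The action $G\times Y\to Y$ is smooth. Differentiation under the
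integral sign therefore gives $D\subset\I(\rho)^\infty$.
\end{proof}

\section{The support of a unitary module}

Let $H$ be any unitary module. For an open set $O\subset X$, let $P_O$ be
the orthogonal projection onto the closed span of $\g(O)H^\infty$, and put
$Q_O=1-P_O$. By (S3), $Q_OH$ consists of the vectors fixed by the flows of
all fields in $\g(O)$. By (S1) and partitions of unity,
\begin{equation}\label{union}
\pi(g)P_O\pi(g)^{-1}=P_{gO},\qquad
P_{\bigcup_iO_i}=\bigvee_iP_{O_i}.
\end{equation}

\begin{lemma}\label{commute}
Any two of the projections $P_O$ commute.
\end{lemma}

\begin{proof}
Let $O$ and $O'$ be open. Write $O'=\{\psi>0\}$ with $\psi$ smooth. By
Sard's theorem $O'$ is an increasing union of sets $\{\psi>\varepsilon\}$
with $\varepsilon$ a regular value. By \eqref{union} we may therefore
assume that $O'=\{\varphi>0\}$, where $0$ is a regular value of $\varphi$.

Call $\xi\in\g(O)$ {\em inward} if $\xi\varphi\ge0$ in a neighbourhood of
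$\{\varphi=0\}$. For such a field, $g=\exp(t\xi)$ with $t\ge0$ satisfies
$gO'\subset O'$, so $Q_{gO'}\ge Q_{O'}$. Let $v\in Q_OH$. Then $\pi(g)v=v$,
and hence
\[
\pi(g)Q_{O'}v=Q_{gO'}v .
\]
So $Q_{gO'}v$ and $Q_{O'}v$ have the same norm. As the two projections are
nested, the two vectors are equal. Thus $Q_{O'}v$ is fixed by the flow of
$\xi$, and it is orthogonal to $\xi H^\infty$.

The inward fields span $\g(O)$. Indeed, given $\xi\in\g(O)$, choose a
Riemannian metric and a nonnegative $f\in C_c^\infty(O)$ equal to $1$ on
$\supp\xi$. Then $\eta=f\operatorname{grad}\varphi$ is inward, and so is
$\xi+C\eta$ for large $C$. It follows that $Q_{O'}v\in Q_OH$. A projection
that preserves the range of another projection commutes with it.
\end{proof}

Let $\mathcal F$ be the set of closed subsets of $X$, with the
$\sigma$-algebra generated by the sets
$S_O=\{Z\in\mathcal F: Z\cap O\ne\emptyset\}$. Each $C_n$ is a measurable
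subset of $\mathcal F$ and inherits its usual Borel structure.

\begin{theorem}\label{support}
There is a unique projection valued measure $E$ on $\mathcal F$ with
$E(S_O)=P_O$ for all open $O$. It satisfies
$\pi(g)E(S)\pi(g)^{-1}=E(gS)$.
\end{theorem}

\begin{proof}
The complements of the sets $S_O$ are closed under finite intersections.
This gives uniqueness, and covariance then follows from \eqref{union}.

For existence, take a countable base $\mathcal B$ of relatively compact
open sets. By Lemma~\ref{commute} the $P_B$, $B\in\mathcal B$, have a joint
spectral measure on $\{0,1\}^{\mathcal B}$. By \eqref{union}, almost every
point $\omega$ satisfies the countably many conditions
\[
\omega_B\le\max_i\omega_{B_i}\ \text{ if }B\subset B_1\cup\dots\cup B_l,
\qquad
\omega_B=\sup\{\omega_{B'}:\overline{B'}\subset B\}.
\]
For such $\omega$, let $Z(\omega)$ be the complement of the union of all
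$B$ with $\omega_B=0$. If $\omega_B=0$, then $Z(\omega)$ misses $B$.
Conversely, suppose that $Z(\omega)$ misses $B$. Every $B'$ with
$\overline{B'}\subset B$ is then covered by finitely many $B_i$ with
$\omega_{B_i}=0$. Hence $\omega_{B'}=0$ for all these $B'$, and
$\omega_B=0$. The image $E$ of the joint spectral measure under
$\omega\mapsto Z(\omega)$ thus satisfies $E(S_B)=P_B$. By \eqref{union} the
same holds for all open sets.
\end{proof}

We call $E$ the {\em support measure} of $H$.

\begin{lemma}\label{product}
Let $O_1,\dots,O_r$ be disjoint open sets. The range of
$P_{O_1}\cdots P_{O_r}$ is the closed span of
$\g(O_1)\cdots\g(O_r)H^\infty$.
\end{lemma}

\begin{proof}
Let $D$ be the span of $\g(O_2)\cdots\g(O_r)H^\infty$. By induction,
$\overline D=P_{O_2}\cdots P_{O_r}H$. The space $D$ is stable under
$\g(O_1)$ and its flows. By (S3) and Lemma~\ref{commute}, the orthogonal
complement of $\g(O_1)D$ in $\overline D$ is $Q_{O_1}\overline D$.
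\end{proof}

The group $G$ is not locally compact, so Mackey's imprimitivity theorem
cannot be quoted. Smooth vectors provide a substitute.

\begin{theorem}\label{imprim}
Suppose that the support measure of $H$ is concentrated on $C_n$, $n\ge1$.
Then $H\cong\I(\rho)$ for a continuous unitary representation $\rho$ of
$G_F$. If $H$ is irreducible, then $\rho$ is an irreducible representation
of $J_{n,r}$ for some $r$.
\end{theorem}

\begin{proof}
For $v,w\in H^\infty$ consider the complex measure
$\mu_{v,w}=\langle E(\cdot)v,w\rangle$ on $C_n$. Covariance of $E$ gives
$\mu_{\pi(g)v,\pi(g)w}=g_*\mu_{v,w}$.

\medskip
{\bf Claim 1:} $\mu_{v,w}$ is a smooth density.

Differentiating the last identity gives
\[
-\mu_{v,w}(\xi f)=\mu_{\xi v,w}(f)+\mu_{v,\xi w}(f),\qquad
f\in C_c^\infty(C_n).
\]
Near any point of $C_n$, the coordinate fields of a product chart are
induced by finitely many fields $\xi_a\in\g$. So all partial derivatives of
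$\mu_{v,w}$ are measures, and the claim follows from the Sobolev embedding
theorem.

Let $\beta(v,w)$ be the value of this density on the chosen basis of
$T_FC_n$. The total variation of $\mu_{v,w}$ is at most $\|v\|\|w\|$. Hence
the Sobolev inequality also gives finitely many monomials $u_i$ in the
$\xi_a$ and a constant $C$ such that
\begin{equation}\label{sob}
0\le\beta(v,v)\le C\sum_i\|u_iv\|^2,\qquad v\in H^\infty.
\end{equation}
Let $K$ be the Hilbert space obtained from $(H^\infty,\beta)$ by dividing
out the null vectors and completing. Write $[v]\in K$ for the class of $v$.
The formula
\[
\rho(k)[v]=\Delta(k)^{1/2}[\pi(k)v],\qquad k\in G_F,
\]
defines a unitary representation. It is continuous by \eqref{sob} and (S2).

\medskip
{\bf Claim 2:} $H\cong\I(\rho)$.

For $v\in H^\infty$ put $s_v(g)=[\pi(g)^{-1}v]$. This map is continuous and
satisfies \eqref{ind}, and $\langle s_v,s_w\rangle=\mu_{v,w}$ as densities.
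So $v\mapsto s_v$ extends to a $G$-equivariant isometry
$\Phi:H\to\I(\rho)$, and $\langle f\Phi v,\Phi w\rangle=\langle
E(f)v,w\rangle$ for every bounded measurable function $f$. Expanding the
square gives $\|f\Phi v-\Phi E(f)v\|^2=0$. Hence the range of $\Phi$ is
stable under multiplication by functions. It contains the continuous
sections $s_v$, whose values are dense in every fibre. By partitions of
unity it contains all continuous sections of compact support in its
closure. So $\Phi$ is onto.

\medskip
{\bf Claim 3:} Each $[v]$ is fixed by some $N_r$.

Suppose that $\supp\xi$ misses $F$. Choose an open set $O\supset\supp\xi$
whose closure misses $F$. Then $\xi v\in E(S_O)H$, so $\mu_{\xi v,\xi v}$
vanishes near $F$, and $[\xi v]=0$.

By \eqref{sob} and (S2), the linear map $\xi\mapsto[\xi v]$ is bounded by
some $C^m$-norm on the fields supported in a fixed compact neighbourhood of
$F$. A field with zero $m$-jet at $F$ is a $C^m$-limit of fields that
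vanish near $F$. Hence $[\xi v]=0$ for all $\xi\in\mathfrak n_r$ when
$r\ge m$. Along a smooth path $k_t$ in $N_r$ we get
\[
\frac d{dt}[\pi(k_t)v]=\rho(k_t)[\xi_tv]=0
\]
for suitable $\xi_t\in\mathfrak n_r$. Since $N_r$ is connected, the claim
follows.

\medskip
If $H$ is irreducible, then so is $\rho$, by Claim 2. The vectors fixed by
the normal subgroup $N_r$ form a subrepresentation of $K$. By Claim 3 it is
nonzero for large $r$, and hence equal to $K$.
\end{proof}

\section{Irreducibility and the isomorphism classes of the modules
$\I(\rho)$}

\begin{lemma}\label{taut}
Let $\rho$ be a unitary representation of $J_{n,r}$. The support measure of
$\I(\rho)$ is concentrated on $C_n$, and $E(S)$ is multiplication by the
characteristic function of $S$.
\end{lemma}

\begin{proof}
We must show that a section $s$ is fixed by the flows of $\g(O)$ if and
only if it vanishes almost everywhere on $S_O$. These flows act trivially
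on the fibres over $C_n\setminus S_O$, which gives one implication.

Conversely, let $s$ be fixed. Then
\[
\nu(B)=\int_{C_n}\#(Z\cap B)\,\|s(Z)\|^2
\]
is a finite measure on $X$, invariant under these flows. Given $x\in O$,
take a field $f\partial_1\in\g(O)$ supported in a chart, with $f\ge0$ and
$f(x)>0$. The first coordinate does not decrease along its flow. So a small
neighbourhood of $x$ has pairwise disjoint images under the maps
$\exp(mf\partial_1)$, $m\ge0$, and it has measure zero. Thus $\nu(O)=0$,
and $s$ vanishes almost everywhere on $S_O$.
\end{proof}

\begin{theorem}\label{iso}
Let $\rho$ and $\rho'$ be unitary representations of $J_{n,r}$ and
$J_{n',r'}$. Then $\Hom_G(\I(\rho),\I(\rho'))$ is zero if $n\ne n'$, and is
isomorphic to $\Hom_{G_F}(\rho,\rho')$ if $n=n'$. In particular $\I(\rho)$
is irreducible if and only if $\rho$ is, and $\I(\rho)$ determines $n$ and
$\rho$ up to equivalence.
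\end{theorem}

\begin{proof}
Apply the construction of Theorem~\ref{imprim} to $H=\I(\rho)$, and let
$\rho_1$ be the resulting representation of $G_F$. On the space $D$ from
Proposition~\ref{smooth} we have $\beta(s,s)=\|s(1)\|^2$, by
Lemma~\ref{taut}. So the closure of $[D]$ is a copy of $\rho$ inside
$\rho_1$. The isomorphism $\Phi:H\to\I(\rho_1)$ maps the dense $G$-stable
space $D$ into sections with values in this copy. Hence $\rho_1=\rho$. The
same holds for $\rho'$.

Let $T$ be a bounded intertwining operator. It preserves smooth vectors.
Both $T$ and $T^*$ preserve fixed vectors, so $T$ intertwines the
projections $P_O$, and hence the support measures. Thus $T=0$ unless
$n=n'$. If $n=n'$, then $\mu_{Tv,Tv}\le\|T\|^2\mu_{v,v}$. Therefore
$[v]\mapsto[Tv]$ extends to an operator $T_F\in\Hom_{G_F}(\rho,\rho')$, and
$s_{Tv}=T_F\circ s_v$. So $T$ is obtained by applying $T_F$ pointwise.
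Conversely, every element of $\Hom_{G_F}(\rho,\rho')$, applied pointwise,
is an intertwining operator.
\end{proof}

\section{There are no other modules with nonzero annihilator}

The link between the annihilator and the support measure is the following
identity. For a function $f$ and vector fields $\eta,\vartheta,\zeta$,
\begin{equation}\label{diff}
\begin{aligned}
[f^2\eta,[\vartheta,\zeta]]-2[f\eta,[f\vartheta,\zeta]]
&+[\eta,[f^2\vartheta,\zeta]]\\
&=-2\,\zeta(f)\big(\vartheta(f)\eta+\eta(f)\vartheta\big).
\end{aligned}
\end{equation}
It follows by expanding with $[f\eta,\zeta]=f[\eta,\zeta]-\zeta(f)\eta$.
The left side is a local form of the operator $\omega^{(2)}_{l,m}$ of
\cite{LLZ}, acting in the adjoint module.

\begin{proposition}\label{finite}
Let $H\neq0$ be a unitary module, and suppose that $\Ann H$ contains a
nonzero element of degree $r$. Then the support measure of $H$ is
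concentrated on sets with fewer than $r$ points.
\end{proposition}

\begin{proof}
Clearly $r\ge1$. Write the element as
\[
u=\sum_\nu\zeta_1^\nu\cdots\zeta_r^\nu+(\text{terms of lower degree}),
\]
where $\sigma=\sum_\nu\zeta_1^\nu\otimes\dots\otimes\zeta_r^\nu$ is a
nonzero symmetric tensor of complex vector fields. We view $\sigma$ as a
nonzero smooth section of the external tensor power of the complexified
tangent bundle over $X^r$. It is nonzero at some point with distinct
coordinates. Choose disjoint charts $O_1,\dots,O_r$ such that $\sigma$
vanishes nowhere on $O_1\times\dots\times O_r$. Let $\mathcal A_j$ be the
augmentation ideal of $U(\g(O_j))$. It acts on $U(\g)$ by the adjoint
action, written with a dot, and it preserves $\Ann H$.

\medskip
{\bf Claim 1:} For $a_j\in\mathcal A_j$,
\begin{equation}\label{separate}
a_1\cdots a_r\cdot u=r!\sum_\nu(a_1\cdot\zeta_1^\nu)\cdots
(a_r\cdot\zeta_r^\nu).
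\end{equation}

Expand the left side by the Leibniz rule. In each term, every $a_j$ acts on
at least one letter. That letter then has support in $O_j$, and is killed
by $\g(O_i)$ for $i\ne j$. So words of length less than $r$ contribute
nothing, and in a word of length $r$ each $a_j$ acts on exactly one letter.
The resulting letters commute, and $\sigma$ is symmetric. This proves the
claim.

\medskip
{\bf Claim 2:} Let $x_i$ be a coordinate on $O_j$ and let $\eta\in\g(O_j)$.
Some element of $\mathcal A_j$ acts on vector fields by
$\zeta\mapsto\zeta(x_i)\eta$.

Use \eqref{diff} with $f=x_i$, and with $\vartheta\in\g(O_j)$ equal to
$\partial_i$ near $\supp\eta$. This gives the operator
$\zeta\mapsto\zeta(x_i)\big(\eta+\eta(x_i)\partial_i\big)$. The map
$\eta\mapsto\eta+\eta(x_i)\partial_i$ is a bijection of $\g(O_j)$, so the
claim follows.

\medskip
{\bf Claim 3:} $\g(O_1)\cdots\g(O_r)\subset\Ann H$.

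Fix $v,w\in H^\infty$. By (S2) and the Schwartz kernel theorem there is a
tensor valued distribution $T$ on $O_1\times\dots\times O_r$ with
\[
T(\eta_1\otimes\dots\otimes\eta_r)=\langle\eta_1\cdots\eta_rv,w\rangle,
\qquad\eta_j\in\g(O_j).
\]
Insert the operators of Claim 2 into \eqref{separate}. We obtain
\[
T\big(\sigma^{i_1\dots i_r}\,\eta_1\otimes\dots\otimes\eta_r\big)=0
\]
for all $\eta_j$ and for every component $\sigma^{i_1\dots i_r}$ of
$\sigma$. Hence $\sigma^{i_1\dots i_r}T=0$. These components have no common
zero, so $T=0$.

\medskip
By Lemma~\ref{product}, $P_{O_1}\cdots P_{O_r}=0$. So for each $g\in G$,
the closed sets that meet all of $gO_1,\dots,gO_r$ form an $E$-null set.
The $r$-element sets with one point in each $O_j$ form a nonempty open
subset of $C_r$, and countably many translates of it cover $C_r$.
Consequently the closed sets with at least $r$ points form an $E$-null set.
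\end{proof}

The next two lemmas produce nonzero elements of the annihilator.

\begin{lemma}\label{dependent}
Suppose that $g_1,\dots,g_m\in G$ induce distinct diffeomorphisms, and that
the operators $\pi(g_j)$ are linearly dependent. Then $\Ann H\ne0$.
\end{lemma}

\begin{proof}
We may assume that $\sum_ja_j\pi(g_j)=0$, with $g_1=1$ and $a_1\ne0$. For
$i=2,\dots,m$ choose successively a point $x_i$ moved by $g_i$, in such a
way that the finite sets $\{g_jg_i^{-1}x_i:1\le j\le m\}$ are pairwise
disjoint. Each choice has to avoid only finitely many points. Choose a
nonzero $\xi_i\in\g$ supported near $x_i$, and put
$\eta_{ij}=(g_jg_i^{-1})_*\xi_i$. If the supports are small enough, then
$\eta_{i1}\ne\xi_i=\eta_{ii}$, and fields $\eta_{ij}$ with different first
indices commute.

Apply the operations $T\mapsto\xi_iT-T\eta_{i1}$, $i=2,\dots,m$, to the
relation. Since $\pi(g_j)\eta_{i1}=\eta_{ij}\pi(g_j)$, the result on
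$H^\infty$ is
\[
0=\sum_ja_j\prod_{i=2}^m(\xi_i-\eta_{ij})\,\pi(g_j)
=a_1\prod_{i=2}^m(\xi_i-\eta_{i1}).
\]
The last product is nonzero in the domain $U(\g)$.
\end{proof}

We say that $H$ has {\em finite functional dimension} if some dense
$\g$-submodule of $H^\infty$ can be identified with a space of smooth
sections of a vector bundle of finite rank over a finite dimensional
manifold, on which $\g$ acts by differential operators of bounded order.
Put
\[
s_m(a_1,\dots,a_m)=\sum_{\tau\in S_m}\operatorname{sgn}(\tau)\,
a_{\tau(1)}\cdots a_{\tau(m)}.
\]
The following argument is classical in the study of identities of vector
fields; compare \cite{KKM}.

\begin{lemma}\label{standard}
If $H$ has finite functional dimension, then $s_m(\xi_1,\dots,\xi_m)$ kills
$H^\infty$ for all large $m$ and all complex vector fields $\xi_j$. In
particular $\Ann H\ne0$.
\end{lemma}

\begin{proof}
Let $A_1,\dots,A_m$ be matrix differential operators of order at most $q$
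in a chart. Each coefficient of $s_m(A_1,\dots,A_m)$ is an alternating
multilinear expression in the derivatives of the coefficients of the $A_j$.
Each of its terms contains at most $qm$ differentiations. By alternation, a
nonzero term involves $m$ distinct pairs consisting of a coefficient
position and a multi-index. Let $m_0$ be the number of such pairs of order
at most $2q$. A nonzero term then contains at least $(2q+1)(m-m_0)$
differentiations. This exceeds $qm$ when $m>2m_0$, which proves the first
assertion.

Grouping the factors in pairs shows that $s_{2l}(\xi_1,\dots,\xi_{2l})$ has
degree at most $l$ in $U(\g)$. Its symbol in degree $l$ is
\begin{equation}\label{pf}
l!\,\operatorname{Pf}\big([\xi_i,\xi_j]\big)_{1\le i,j\le2l}.
\end{equation}
This is nonzero for $l$ noncommuting pairs of fields supported in $l$
disjoint open sets.
\end{proof}

We now come to the main result for an arbitrary manifold.

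\begin{theorem}\label{main}
For an irreducible unitary module $(\pi,H)$ the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $\Ann H\ne0$.
\item There are $g_1,\dots,g_m\in G$, inducing distinct diffeomorphisms,
such that the operators $\pi(g_j)$ are linearly dependent.
\item The support measure of $H$ is concentrated on finite sets.
\item $H$ is trivial, or $H\cong\I(\rho)$ for an irreducible unitary
representation $\rho$ of some $J_{n,r}$.
\end{enumerate}
These conditions hold whenever $H$ has finite functional dimension. Every
$\I(\rho)$ in {\rm(d)} is irreducible, and it determines $n$ and $\rho$.
\end{theorem}

\begin{proof}
Lemma~\ref{dependent} shows that (b) implies (a), and
Proposition~\ref{finite} shows that (a) implies (c).

Assume (c), and put $C_0=\{\emptyset\}$. The projections $E(C_n)$ commute
with $G$ and add up to $1$, so one of them equals $1$. If $n=0$, then
$P_X=0$ and $H$ is trivial. Otherwise Theorem~\ref{imprim} gives (d).

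Assume (d), with $n=0$ in the trivial case. Take disjoint nonempty open
sets $O_0,\dots,O_n$. By Lemma~\ref{taut}, $P_{O_0}\cdots P_{O_n}=0$.
Choose $\xi_j\in\g(O_j)$ such that $\exp\xi_j$ moves some point. The
operators $\pi(\exp\xi_j)-1$ commute, and the $j$th one has range in
$P_{O_j}H$. So their product is zero, which gives (b).

The remaining assertions are Lemma~\ref{standard} and Theorem~\ref{iso}.
\end{proof}

\section{The list for the Virasoro algebra}

Let $X=\R/2\pi\Z$, with coordinate $\theta$. Then $G$ is the group of
diffeomorphisms of $\R$ that commute with translation by $2\pi$. The
{\em Virasoro group} is the simply connected central extension of $G$ by
$\R$ whose Lie algebra cocycle is a nonzero multiple of
$\int f(g'''+g')\,d\theta$. Its complexified Lie algebra contains $\V$,
with $d_m=-\ii e^{\ii m\theta}\partial_\theta$. Unitary modules over it and
finite functional dimension are defined as before.

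In an irreducible unitary module $H$, the element $c$ acts by a real scalar
$\dot c$, and the central element $\exp(2\pi\ii d_0)$ also acts by a
scalar. Averaging over rotations shows that the smooth eigenvectors of
$d_0$ span a dense weight $\V$-module $V\subset H$.

\begin{lemma}\label{charge}
If an element of $U(\V)$ outside the ideal $(c-\dot c)$ kills $V$, then
$\dot c=0$.
\end{lemma}

\begin{proof}
This follows from the theorem of Pham and Tan \cite{PT}, but it is also a
consequence of Sect.~5. Let the element have degree $r\ge1$ modulo
$c-\dot c$. Fields with disjoint supports still commute in the central
extension, and a bracket depends only on the images of its arguments in
$\g$. Repeat Claims 1--3 of Proposition~\ref{finite}, with $a_j$ replaced
by $\vartheta_ja_j$ for fixed $\vartheta_j\in\g(O_j)$, and with
\[
T(\eta_1\otimes\dots\otimes\eta_r)
=\langle[\vartheta_1,\eta_1]\cdots[\vartheta_r,\eta_r]v,w\rangle .
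\]
We find that $[\vartheta_1,\eta_1]\cdots[\vartheta_r,\eta_r]$ acts as zero
for all $\vartheta_j,\eta_j\in\g(O_j)$.

Let $f\in C_c^\infty(O_j)$, and let $\zeta_m\in\g(O_j)$ equal
$\theta^m\partial_\theta$ near $\supp f$. The sum
\[
\sum_{i=0}^3(-1)^i\binom3i[\theta^if\partial_\theta,\zeta_{3-i}]
\]
has zero image in $\g$, and it equals a nonzero constant times
$(\int f)\,c$. So $c$ is a linear combination of brackets of elements of
$\g(O_j)$, for every $j$. Hence $\dot c^{\,r}=0$.
\end{proof}

Let $A_r$ be the group of $(r+1)$-jets at $0$ of increasing diffeomorphisms
of $\R$ that fix $0$. Its Lie algebra has the basis
$e_j=x^{j+1}\partial_x$, $0\le j\le r$, and is a real form of
$\mathfrak a_r$. Call the following functionals {\em letters}, where
$s\in\R$ and $\epsilon=\pm1$:
\begin{equation}\label{letters}
s\,e_0^*\ \ (k=0),\qquad
\epsilon\,e_k^*\ \ (k\text{ odd}),\qquad
\epsilon\,e_k^*+s\,e_{k/2}^*\ \ (k\ge2\text{ even}).
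\end{equation}
The integer $k\geq0$ is the {\em order} of the letter. For a letter $\chi$
of order $k\le r$, let $B_\chi\subset A_r$ be the connected subgroup whose
Lie algebra is spanned by the $e_j$ with $j\ge k/2$. Let $K_\chi$ be the
representation of $A_r$ unitarily induced from the character of $B_\chi$
with differential $\ii\chi$. It acts in $L^2(\R^{\lceil k/2\rceil})$ and
does not depend on $r\geq k$.

\begin{lemma}\label{dual}
The group $A_r$ is of type I. Its irreducible unitary representations are
the $K_\chi$, where $\chi$ is a letter of order at most $r$, and they are
pairwise inequivalent.
\end{lemma}

\begin{proof}
The group $A_r$ is simply connected and completely solvable. Such a group
is of type I, and its irreducible unitary representations correspond
bijectively to its coadjoint orbits. The representation attached to $\chi$
is induced from any real polarization $\mathfrak p$ such that
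$\chi+\mathfrak p^\perp$ lies in the orbit of $\chi$; see \cite{Be}.

We find the orbits as in the complex case \cite{PS}. The functionals
$s\,e_0^*$ are fixed points. For any other $\chi$, let $k\ge1$ be the
largest index with $\chi(e_k)\ne0$. Both $k$ and the sign $\epsilon$ of
$\chi(e_k)$ are invariants, and the flow of $e_0$ makes
$\chi(e_k)=\epsilon$. For $j\ge1$, the flow of $e_j$ fixes $\chi(e_i)$ for
$i>k-j$, and it changes $\chi(e_{k-j})$ at the constant rate $\pm(k-2j)$.
Using $j=1,\dots,k$ in turn, we bring $\chi$ to the form \eqref{letters}.

For even $k$, identify $\chi$ with the quadratic differential
$q\,dx^2$, where $q=\sum_j\chi(e_j)x^{-j-2}$ modulo $x^{-1}\R[[x]]$. The
residue of $\sqrt{\epsilon q}\,dx$, taken with positive leading
coefficient, is an invariant of the orbit. For a letter it equals
$\epsilon s/2$. So distinct letters lie in distinct orbits.

The span $\mathfrak p$ of the $e_j$ with $j\ge k/2$ is a subalgebra,
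isotropic for $\chi([\cdot,\cdot])$. Its codimension $\lceil k/2\rceil$ is
half the rank of this form, so it is a polarization. The reduction above,
with $j>k/2$, shows that $\chi+\mathfrak p^\perp$ lies in the orbit.
\end{proof}

Take $F=\frac{2\pi}n\Z/2\pi\Z$, and let $\tau\in G$ be translation by
$-2\pi/n$. Then
\[
J_{n,r}=A_r^n\rtimes\langle\tau\rangle,\qquad\langle\tau\rangle\cong\Z,
\]
where $\tau$ permutes the factors cyclically. Let $w=(\chi_1,\dots,\chi_n)$
be a word in letters of order at most $r$. Let $p$ be its least cyclic
period, and let $z\in\C$ with $|z|=1$. Make $\tau^p$ act on
$K_{\chi_1}\otimes\dots\otimes K_{\chi_n}$ as $z$ times the corresponding
cyclic permutation of the factors. Let $\rho(w,z)$ be the representation of
$J_{n,r}$ induced from this representation of
$A_r^n\rtimes\langle\tau^p\rangle$, and put
\[
\HH(w,z)=\I(\rho(w,z)).
\]
The central element $\tau^n=\exp(2\pi\ii d_0)$ acts by $z^{n/p}$. So the
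weights lie in $\alpha+\Z$, where $e^{2\pi\ii\alpha}=z^{n/p}$.

For $n=1$ and $z=e^{2\pi\ii\alpha}$ we write $\overline\NN(\chi,\alpha)$
for this module. It consists of functions $s:\R\to K_\chi$ with
$s(\theta+2\pi)=z\,s(\theta)$. By \eqref{ind}, the field $f\partial_\theta$
acts on it by
\[
f\partial_\theta+\tfrac12f'+\sum_{j=0}^r\frac{f^{(j+1)}}{(j+1)!}\,e_j .
\]
On the vectors $e^{\ii(\alpha+l)\theta}v$ with $v\in K_\chi^\infty$, this
is formula \eqref{llz} with $\bar d_j=\ii^je_j+\frac12\delta_{j,0}$. Thus
$\overline\NN(\chi,\alpha)$ is the Hilbert completion of the module
$\NN(K_\chi^\infty,\alpha)$ of \cite{LLZ}.

\begin{theorem}\label{vir}
Let $H$ be an irreducible unitary module over the Virasoro group, with
central charge $\dot c$ and weight module $V$. The following are
equivalent.
\begin{enumerate}[\rm(a)]
\item Some element of $U(\V)$ outside the ideal $(c-\dot c)$ kills $V$.
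\item The image of $U(\V)$ in $\operatorname{End}V$ has finite
Gelfand--Kirillov dimension.
\item $H$ has finite functional dimension.
\item $H$ is trivial, or a direct summand of a tensor product
$\overline\NN(\chi_1,\alpha_1)\otimes\dots\otimes
\overline\NN(\chi_n,\alpha_n)$.
\item $H$ is trivial, or isomorphic to some $\HH(w,z)$.
\end{enumerate}
Every $\HH(w,z)$ is irreducible. Moreover $\HH(w,z)\cong\HH(w',z')$ if and
only if $z=z'$ and $w'$ is a cyclic rotation of $w$.
\end{theorem}

\begin{proof}
By Lemma~\ref{dual}, the group $A_r^n$ is of type I, and its irreducible
representations are indexed by words of length $n$. The orbits of $\tau$ on
words are finite, with cyclic stabilizers. So by Mackey's theory of group
extensions \cite{Ma}, the $\rho(w,z)$ are all the irreducible unitary
representations of $J_{n,r}$, and the only equivalences among them come
from rotating $w$. The last two assertions now follow from
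Theorem~\ref{iso}.

Assume (a). By Lemma~\ref{charge}, $\dot c=0$. So $H$ is a unitary module
over $G$ with $\Ann H\ne0$, and Theorem~\ref{main} gives (e).

Assume (e). The representation $\rho(w,z)$ is induced from a character of
the subgroup
$B=(B_{\chi_1}\times\dots\times B_{\chi_n})\rtimes\langle\tau^p\rangle$. By
induction in stages, $\HH(w,z)$ is the space of square integrable sections
of a $G$-equivariant line bundle over the manifold $Y/B$. Vector fields act
on its smooth sections of compact support by first order operators. This
gives (c).

Assume (c). The proof of Lemma~\ref{standard} shows that
$s_{2l}(d_1,\dots,d_{2l})$ kills $V$ for large $l$. Its symbol \eqref{pf}
is nonzero. Indeed, setting $d_{2l+1}=1$ and all other $d_m=0$ leaves an
antidiagonal matrix with nonzero entries. This gives (a).

Conditions (a) and (b) are equivalent by the theorem of Iyudu and Sierra
\cite{IS}: the algebra $U(\V)/(c-\dot c)$ has infinite Gelfand--Kirillov
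dimension, and each of its proper quotients has finite Gelfand--Kirillov
dimension.

It remains to compare (d) and (e). The tensor product in (d) is a space of
square integrable sections over $X^n$. The diagonals have measure zero.
Their complement consists of $(n-1)!$ open $G$-orbits, one for each cyclic
order of the $n$ points. Fix one orbit, and let $w$ be the word obtained by
reading the letters in that order. The stabilizer of an ordered
configuration in this orbit is the preimage of
$A_r^n\times\langle\tau^n\rangle$ in $G_F$. The element $\tau^n$ acts on
the fibre by $e^{2\pi\ii\alpha}$, where $\alpha=\alpha_1+\dots+\alpha_n$.
Inducing first to $A_r^n\rtimes\langle\tau^p\rangle$, then to $J_{n,r}$ and
then to $G$, we see that the sections over this orbit form the module
\begin{equation}\label{tensor}
\bigoplus_{z^{n/p}=e^{2\pi\ii\alpha}}\HH(w,z).
\end{equation}
So every irreducible summand of the tensor product is some $\HH(w,z)$, and
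every $\HH(w,z)$ occurs in this way.
\end{proof}

The manifold $Y/B$ in the proof has dimension
$n+\sum_j\lceil k_j/2\rceil$, where $k_j$ is the order of $\chi_j$. This is
the number of variables in our realization of $\HH(w,z)$.

\section{Examples}

\noindent{\bf Example 1.} Let $n=1$ and $\chi=s\,e_0^*$. Then $K_\chi$ is
one dimensional, and
\[
d_mv_l=\big(\alpha+l+m(\tfrac12+\ii s)\big)v_{l+m}.
\]
These are the unitary modules of the intermediate series in \cite{CP}. All
other $\HH(w,z)$ have infinite dimensional weight spaces.\qed

\

\noindent{\bf Example 2.} Let $n=1$ and
$\chi=\epsilon\,e_2^*+s\,e_1^*$. Then $K_\chi=L^2(\R)$, with
$e_0=\partial_y$, $e_1=\ii s\,e^y$ and $e_2=\ii\epsilon\,e^{2y}$. Hence
\[
d_m(v\otimes t^l)=\Big(\alpha+l+m\big(\partial_y+\tfrac12\big)
-\frac{m^2}2s\,e^y-\frac{m^3}6\ii\epsilon\,e^{2y}\Big)v\otimes t^{l+m}.
\]
These are the unitary counterparts of the modules
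$\Gamma(\alpha_1,\alpha_2,\lambda_1,\lambda_2)$ of \cite{LLZ} with
$\lambda_2\ne0$.\qed

\

\noindent{\bf Example 3.} By \eqref{tensor}, the module
$\overline\NN(\chi_1,\alpha_1)\otimes\overline\NN(\chi_2,\alpha_2)$ is
irreducible if $\chi_1\ne\chi_2$. It depends on $\alpha_1$ and $\alpha_2$
only through their sum. If $\chi_1=\chi_2$, it is a sum of two inequivalent
irreducible modules. A product of $n$ factors with distinct letters is a
sum of $(n-1)!$ inequivalent irreducible modules.\qed

\

\noindent{\bf Example 4.} Let $X=\R^N$ with $N\ge3$. Then
$\pi_1(C_n)=S_n$. So the irreducible unitary modules with nonzero
annihilator are indexed by $n$ and an irreducible unitary representation of
an extension of $S_n$ by a connected jet group. Representations of $S_n$
itself give the summands of $L^2(\R^N)^{\otimes n}$. For $N=2$ the Artin
braid group takes the place of $S_n$.\qed

\end{document}
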